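\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Global stability of large traveling waves on\\ cosmic strings and domain walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A vortex line of the abelian Higgs model on $\R^{1+3}$ can carry a transverse wave of arbitrary shape and amplitude, moving at the speed of light. We prove that these exact solutions, found by Vachaspati and Vachaspati in 1990, are nonlinearly stable for all time when the wave has finite energy and its slope has bounded variation. The result holds for the unit vortex at every coupling, and for all vortices at subcritical coupling. In the frame of the wave, a perturbed solution converges to a traveling wave with a nearby profile. We begin with the scalar analogue, a wave on a domain wall, where we obtain a stability inequality in every dimension and for perturbations of any size.
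\end{abstract}

\section{Introduction}

Let $t$ denote time, $x\in\R$ a coordinate along a string or wall, and $y\in\R^k$ the coordinates transverse to it, with $k=2$ for a string and $k=1$ for a wall. Set
\begin{equation}
\xi=\frac{t+x}{2},\qquad \eta=\frac{t-x}{2},\qquad \partial_\xi=\partial_t+\partial_x,\qquad \partial_\eta=\partial_t-\partial_x .
\end{equation}
Vachaspati and Vachaspati \cite{VV} observed that replacing $y$ by $y-f(\xi)$ in a static wall or string gives another exact solution of the field equations, for any function $f$. We study the stability of these traveling waves. Throughout, $f:\R\to\R^k$ is smooth and
\begin{equation}\label{M}
M=\sup_{\R}|f'|+\int_\R|f''|<\infty .
\end{equation}
The number $M$ is not assumed small. The wave is invariant along $\partial_\eta$ and along
\begin{equation}
X=\partial_\xi+f'(\xi)\cdot\nabla_y .
\end{equation}

\subsection{Domain Walls}

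The scalar case shows the mechanism with little technical work. For $d\ge2$, consider
\begin{equation}\label{wall}
\phi_{\xi\eta}-\Delta'\phi-\phi_{yy}+h(\phi)h'(\phi)=0,\qquad (x,x',y)\in\R\times\R^{d-2}\times\R ,
\end{equation}
where $\Delta'$ and $\nabla'$ act on $x'$. The function $h$ is smooth and positive on $(-1,1)$, extends smoothly to $\R$, and satisfies $h(\pm1)=0$ and $h'(-1)>0>h'(1)$. This includes the $\phi^4$ and sine-Gordon equations. The kink $H$ solves $H'=h(H)$, $H(0)=0$, and the traveling wave is $\phi_f=H(y-f(\xi))$.

We call a smooth solution of \eqref{wall} \emph{localized} if $\phi-\phi_f$ and all its derivatives decay faster than any power of $|(x',y)|$, locally uniformly in $(t,x)$. Its relative energy is
\begin{equation}
\cE(t)=\int_{\R^d}\Big(\phi_\eta^2+(X\phi)^2+|\nabla'\phi|^2+(\phi_y-h(\phi))^2\Big)\,dx\,dx'\,dy .
\end{equation}
This quantity vanishes exactly when the Cauchy data at time $t$ are those of $\phi_{f+b}$ for a constant $b$.

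\begin{thm}\label{thm1}
Assume \eqref{M}, and let $\phi$ be a localized solution of \eqref{wall} for $0\le t<T\le\infty$. Then
\begin{equation}\label{wallE}
\cE(t)\le C(1+M^2)\,\cE(0),\qquad 0\le t<T,
\end{equation}
with an absolute constant $C$. Moreover, there are $\varepsilon_0,C'>0$, depending on $h,d,M$, such that if $\cE(0)\le\varepsilon_0^2$, then for every $t<T$ and every unit cube $I\subset\R^{d-1}$,
\begin{equation}\label{wallloc}
\inf_{b\in\R}\|\phi(t)-\phi_{f+b}(t)\|_{L^2(I\times\R)}\le C'\cE(0)^{1/2}.
\end{equation}
\end{thm}

\subsection{Cosmic Strings}

On $\R^{1+3}$, with metric $g$ of signature $(-,+,+,+)$, let $\Phi$ be a complex field and $A$ a real one-form. Put $D=\partial-iA$ and $F=dA$. The abelian Higgs equations with coupling $\lambda>0$ are
\begin{equation}\label{AH}
D^\mu D_\mu\Phi+\frac\lambda2(1-|\Phi|^2)\Phi=0,\qquad \partial^\mu F_{\mu\nu}+\Im(\overline\Phi D_\nu\Phi)=0 .
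\end{equation}
The \emph{cross section} of a solution at $(t,x)$ is the function $u(t,x)=(\Phi,A_1,A_2)(t,x,\cdot)$ of $y\in\R^2$. Its energy is
\begin{equation}
\cW(u)=\frac12\int_{\R^2}\Big(|D_1\Phi|^2+|D_2\Phi|^2+F_{12}^2+\frac\lambda4(1-|\Phi|^2)^2\Big)dy .
\end{equation}
Let $u_*=(\Phi_*,A_*)$ be the radially symmetric vortex of degree $N$, a critical point of $\cW$ \cite{NO,JT,GS}. The traveling wave is its pullback under $(t,x,y)\mapsto y-f(\xi)$:
\begin{equation}\label{strwave}
\Phi=\Phi_*(y-f(\xi)),\qquad A=\sum_{j=1}^2A_{*j}(y-f(\xi))\,\big(dy_j-f_j'(\xi)\,d\xi\big).
\end{equation}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the real inner product and norm of $\cH=L^2(\R^2;\C\times\R^2)$. Cross sections are compared modulo gauge:
\begin{equation}
\dist\big((\Phi,A),(\widetilde\Phi,\widetilde A)\big)=\inf_{\gamma\in H^1_{\rm loc}(\R^2;\R)}\big\|(\Phi-e^{i\gamma}\widetilde\Phi,\;A-\widetilde A-\nabla\gamma)\big\| .
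\end{equation}
For a vector field $Z$, define the gauge covariant derivative of the cross section by
\begin{equation}
U_Z=(D_Z\Phi,F_{Z1},F_{Z2}),
\end{equation}
and abbreviate $U_\xi,U_\eta,U_j$ for $Z=\partial_\xi,\partial_\eta,\partial_{y_j}$. The relative energy is now
\begin{equation}
\cE(t)=\int_\R\Big(\|U_\eta\|^2+\|U_X\|^2+\|F_{tx}\|_{L^2_y}^2+2\cW(u)-2\cW(u_*)\Big)dx .
\end{equation}
It vanishes for \eqref{strwave}. We call a smooth solution of \eqref{AH} \emph{localized} if $1-|\Phi|^2$, $D\Phi$, $F$ and all their covariant derivatives decay faster than any power of $|y|$, locally uniformly in $(t,x)$. Our main theorem is the following.

\begin{thm}\label{thm2}
Suppose that $N=\pm1$ and $\lambda>0$, or that $N\ne0$ and $0<\lambda<1$. Assume \eqref{M} and $f'\in L^2(\R)$. There are $\varepsilon_0,C>0$, depending only on $\lambda$, $N$, $M$ and $\|f'\|_{L^2}$, with the following property. Let $(\Phi,A)$ be a localized solution of \eqref{AH} for $0\le t<T\le\infty$ whose data satisfy, for some $\varepsilon\le\varepsilon_0$,
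\begin{equation}\label{data}
\sup_x\dist\big(u(0,x),u_*(\cdot-f(x/2))\big)\le\varepsilon,\quad \cE(0)\le\varepsilon^2,\quad \int_\R\big(\|U_\eta\|+\|U_X\|\big)(0,x)\,dx\le\varepsilon .
\end{equation}
Then, for all $t<T$ and $x\in\R$,
\begin{equation}\label{stab}
\dist\big(u(t,x),u_*(\cdot-f(\xi))\big)\le C\varepsilon,\qquad 0\le\cE(t)\le C\cE(0).
\end{equation}
If $T=\infty$, there is a profile $f_\infty$ with $\|f_\infty-f\|_{L^\infty}+\|f_\infty'-f'\|_{L^2}\le C\varepsilon$ such that
\begin{equation}\label{asym}
\lim_{t\to\infty}\dist\big(u(t,2\xi-t),u_*(\cdot-f_\infty(\xi))\big)=0\qquad\text{for every }\xi\in\R .
\end{equation}
\end{thm}

\begin{rem}
By finite speed of propagation, smooth compactly supported perturbations of the data of either wave produce localized solutions. For a fixed support, \eqref{data} holds if the perturbation is small in $C^1$. Our estimates are a priori estimates, uniform in $T$. For the global regularity of Yang--Mills--Higgs fields on $\R^{1+3}$, which we do not use, see \cite{EM}.
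\end{rem}

\begin{rem}
Some restriction on $(\lambda,N)$ is unavoidable, since the vortex itself is unstable when $\lambda>1$ and $|N|\ge2$ \cite{GS,Gu}. The only other case left out is $\lambda=1$, $|N|\ge2$, where the vortex can split at no cost in energy. We do not obtain a rate in \eqref{asym}. For walls, we do not show that the shift $b$ in \eqref{wallloc} stays small.
\end{rem}

\subsection{Previous Results}

Stability theory for walls and strings has mostly concerned the straight case $f=0$. The one-dimensional kink is orbitally stable \cite{HPW}. Cuccagna \cite{Cu} proved asymptotic stability, with decay rates, for the flat $\phi^4$ wall in $\R^{1+3}$. For vortices, Gustafson and Sigal \cite{GS} determined linear stability, and Gustafson \cite{Gu} proved nonlinear stability in $\R^{1+2}$, that is, for perturbations independent of $x$.

Curved walls and strings were studied by Jerrard \cite{Je}, Czubak and Jerrard \cite{CJ}, and del Pino, Jerrard and Musso \cite{DJM}. They show that suitably prepared solutions follow timelike minimal surfaces on bounded time intervals, as the thickness tends to zero.

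Global stability of large traveling waves is known for the limiting minimal surface equation, by Abbrescia and Wong \cite{AW} and Liu and Zhou \cite{LZ}, and for certain semilinear systems with the null condition, by Anderson and Zbarsky \cite{AZ}. Cha and Shao \cite{CS} proved it for quasilinear systems in $1+1$ dimensions, building on \cite{LYY,Zha}. These equations contain no massive modes, so they do not describe the radiation or the internal vibrations of a defect of finite thickness.

To our knowledge, no global stability theorem was available for the waves of \cite{VV} with $f''\not\equiv0$. For walls, the recent paper \cite{Ka} constructs such solutions and notes that its linear stability statements do not cover them. Even for $f=0$, we have not found the uniform control \eqref{stab} of the position of a string in the literature.

\subsection{Relation to Conservation Laws}

The difference between the energy and the momentum in the direction of the wave is conserved. For a string, this says that
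\[
\int_\R\big(\|U_\eta\|^2+\|F_{tx}\|_{L^2_y}^2+2\cW(u)-2\cW(u_*)\big)\,dx
\]
is constant in time. For a wall, the corresponding statement is an instance of Bogomolny's bound \cite{Bo}. This quantity vanishes for \emph{every} profile $f$. It therefore cannot prevent a large wave from changing shape, or from handing its energy over to radiation that moves almost in parallel with it. The missing term is $\|U_X\|^2$, and since $X$ is not a symmetry of the equations, no conservation law controls it.

\subsection{Main Features}

The organizing idea comes from Cha and Shao \cite{CS}. One first estimates the $\eta$-derivative, including its flux through each null line $\xi=\text{const}$. Only afterwards does one estimate the other derivative. The large errors created by the wave carry a coefficient that is integrable in $\xi$, so they can be integrated line by line against the fluxes.

In \cite{CS}, the nonlinear terms are handled by a null condition and spatial weights. Here the cross section has infinitely many massive modes, which interact quadratically without derivatives, and that route is closed. We instead combine the conservation laws for energy and for transverse momentum into an exact identity, in the spirit of the relative energy method. Its only source term is $f''(\xi)\cdot\Lambda$. The quantity $\Lambda$ is bounded by the product of the $\eta$-derivative and the distance of the cross section from a static defect. Both factors have fluxes through the lines $\xi=\text{const}$, so the scheme of \cite{CS} closes. No dispersive estimate and no assumption on internal modes is needed.

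Two further points arise for strings. The energy does not make each cross section small in $H^1$, so we carry out the usual modulation argument (compare \cite{Gu}) in an $L^2$ neighborhood of the vortices. Also, the position of the string solves a $(1+1)$-dimensional wave equation with a source in divergence form. In d'Alembert's formula this source reduces to the same fluxes, which bounds the displacement uniformly.

\subsection{Outline}

Section \ref{sec2} contains two lemmas on balance laws in $1+1$ dimensions. We apply the first to walls in Section \ref{sec3}, and both to strings in Section \ref{sec4}.

\section{Preliminaries}\label{sec2}

\subsection{Notations}

We write $c=f'(\xi)$, so that $\partial_\eta c=0$. A \emph{trapezoid} is a compact set
\[
\Omega=\{(t,x):0\le t\le t_0,\ \xi\le\xi_0,\ \eta\le\eta_0\}.
\]
Its boundary consists of the bottom on $t=0$, the top on $t=t_0$ (absent if $\Omega$ is a triangle), the right side on $\xi=\xi_0$, and the left side on $\eta=\eta_0$. Horizontal parts carry the measure $dx$ and null sides carry the measure $dt$. Thus $dt=d\eta$ on the right side and $dt=d\xi$ on the left side. If $\partial_\xi K+\partial_\eta J=S$ on $\Omega$, the divergence theorem gives
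\begin{equation}\label{div}
\int_{\rm top}(K+J)+2\int_{\rm right}K+2\int_{\rm left}J=\int_{\rm bottom}(K+J)+\iint_\Omega S\,dx\,dt .
\end{equation}

\subsection{Some Estimates}

Both problems will be reduced to the following pair of identities, for functions $\cP,\cQ,\cB\ge0$ and $\R^k$-valued functions $\Lambda,\Gamma$ of $(t,x)$:
\begin{align}
\partial_\xi\cP+\partial_\eta\cB&=0,\label{I}\\
\partial_\xi(\cB+c\cdot\Lambda)+\partial_\eta(\cQ-c\cdot\Gamma)&=f''(\xi)\cdot\Lambda.\label{II}
\end{align}

\begin{Lemma}\label{flux}
Let $C^1$ functions on a trapezoid $\Omega$ satisfy \eqref{I}, \eqref{II} and
\begin{equation}\label{CS}
|\Lambda|^2\le C_0\cP\cB,\qquad |\Gamma|^2\le C_0\cQ\cB .
\end{equation}
Put $e_0=\int_{\rm bottom}(\cP+\cQ+\cB)$. Then, with $C$ depending only on $C_0$,
\begin{equation}\label{fluxest}
\int_{\rm top}(\cP+\cQ+\cB)+\int_{\rm right}(\cP+\cB)+\int_{\rm left}(\cQ+\cB)\le C(1+M^2)e_0 .
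\end{equation}
\end{Lemma}

\begin{proof}
For $-\eta_0\le\xi_1\le\xi_0$, let $\ell(\xi_1)$ be the right side of the trapezoid $\Omega(\xi_1)=\Omega\cap\{\xi\le\xi_1\}$. Applying \eqref{div} to \eqref{I} on $\Omega(\xi_1)$ gives $\int_{\ell(\xi_1)}\cP\le e_0/2$. Let
\[
Y=\sup_{\xi_1}\int_{\ell(\xi_1)}\cB,
\]
which is finite because $\Omega$ is compact. By \eqref{CS} and the Cauchy--Schwarz inequality on each line,
\begin{equation}\label{source}
\iint_\Omega|f''||\Lambda|\,dx\,dt=2\int_{-\eta_0}^{\xi_0}|f''(\xi_1)|\Big(\int_{\ell(\xi_1)}|\Lambda|\Big)d\xi_1\le CMe_0^{1/2}Y^{1/2}.
\end{equation}
Now add $\kappa=1+C_0M^2$ times \eqref{I} to \eqref{II}. The resulting densities satisfy
\[
K=\cB+c\cdot\Lambda+\kappa\cP\ge\tfrac12(\cP+\cB),\qquad J=\cQ-c\cdot\Gamma+\kappa\cB\ge\tfrac12(\cQ+\cB),
\]
and $K+J\le C(1+M^2)(\cP+\cQ+\cB)$. By \eqref{div} and \eqref{source}, the left-hand side of \eqref{fluxest} for $\Omega(\xi_1)$ is at most
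\[
C(1+M^2)e_0+CMe_0^{1/2}Y^{1/2}.
\]
Taking the supremum over $\xi_1$ shows that $Y$ obeys this same bound. Hence $Y\le C(1+M^2)e_0$, and \eqref{fluxest} follows.
\end{proof}

The second lemma will show that radiation falls behind the wave. In it, functions are expressed in the variables $(\xi,\eta)$.

\begin{Lemma}\label{decay}
Let $\cP,\cB\ge0$ be $C^1$ and satisfy \eqref{I} for all $t\ge0$. Suppose that $\cP+\cB$ is integrable on $t=0$, and that $\sup_\xi\int_{-\xi}^\infty\cB(\xi,\eta)\,d\eta<\infty$. Then, for every $\xi_0$,
\[
n(\xi_0,\eta):=\int_{-\eta}^{\xi_0}\cB(\xi,\eta)\,d\xi\longrightarrow0\qquad\text{as }\eta\to\infty .
\]
\end{Lemma}

\begin{proof}
Formula \eqref{div} on the triangle with vertex $(\xi_0,\eta)$ reads
\[
n(\xi_0,\eta)=\frac12\int_{-2\eta}^{2\xi_0}(\cP+\cB)\big|_{t=0}\,dx-\int_{-\xi_0}^{\eta}\cP(\xi_0,\eta')\,d\eta' .
\]
Both terms are monotone and bounded in $\eta$. So $n(\xi_0,\eta)$ has a limit $n_\infty(\xi_0)$, and
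\[
0\le n_\infty(\xi_0)\le\frac12\int_{-\infty}^{2\xi_0}(\cP+\cB)\big|_{t=0}\,dx .
\]
For $\xi_1<\xi_0$, the nonnegative function $n(\xi_0,\eta)-n(\xi_1,\eta)$ is integrable over $\eta>-\xi_1$, by Fubini's theorem and the hypothesis on $\cB$. Therefore $n_\infty(\xi_0)=n_\infty(\xi_1)$. Let $\xi_1\to-\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

\subsection{Energy Estimates}

Write $h=h(\phi)$ and $h'=h'(\phi)$, and introduce
\[
p=\phi_\eta,\qquad q=\phi_\xi+ch,\qquad \beta=\phi_y-h,\qquad r=\nabla'\phi .
\]
Then $X\phi=q+c\beta$. Equation \eqref{wall} says that $\phi_{\xi\eta}=\Sigma$, where $\Sigma=\Div' r+\beta_y+h'\beta$. Differentiating the definitions, we find
\begin{align*}
p_\xi&=\Sigma, & \beta_\eta&=p_y-h'p, & r_\eta&=\nabla'p,\\
q_\eta&=\Sigma+ch'p, & \beta_\xi&=q_y-h'q-ch'\beta, & r_\xi&=\nabla'q-ch'r,
\end{align*}
together with $\nabla'\beta=r_y-h'r$. Put $W=pq-\beta^2-|r|^2$. These relations give
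\begin{align}
(p^2)_\xi+(\beta^2+|r|^2)_\eta&=2\Div'(pr)+2(p\beta)_y,\label{w1}\\
(\beta^2+|r|^2)_\xi+(q^2)_\eta&=2\Div'(qr)+2(q\beta)_y+2ch'W,\label{w2}\\
(p\beta)_\xi+(q\beta)_\eta&=2\Div'(\beta r)+(pq+\beta^2-|r|^2)_y-2h'W.\label{w3}
\end{align}
The term $ch'pq$ in \eqref{w2} cannot be estimated directly, since $q$ has no flux through the lines $\xi=\text{const}$. It cancels when we add $c$ times \eqref{w3}.

With all integrals taken over $(x',y)$, define
\[
\cP=\int p^2,\quad \cQ=\int(X\phi)^2,\quad \cB=\int(\beta^2+|r|^2),\quad \Lambda=\int p\beta,\quad \Gamma=\int\beta\,X\phi .
\]
The functions $p,q,\beta,r$ vanish for $\phi_f$, so they decay rapidly for a localized solution. Integrating \eqref{w1} gives \eqref{I}. Integrating the sum of \eqref{w2} and $c$ times \eqref{w3} gives \eqref{II}, because
\[
q^2+cq\beta=(X\phi)^2-c\beta\,X\phi,\qquad c\,(p\beta)_\xi=(cp\beta)_\xi-f''p\beta .
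\]
Moreover, \eqref{CS} holds with $C_0=1$. Applying Lemma \ref{flux} and letting $\xi_0,\eta_0\to\infty$ proves \eqref{wallE}.

\subsection{Conclusion of the Proof}

We recall the static stability of the kink; compare \cite{HPW}. Suppose that $\varphi(y)\to\pm1$ as $y\to\pm\infty$ and that $\delta=\|\varphi'-h(\varphi)\|_{L^2}$ is small. If $b$ is a zero of $\varphi$, then
\begin{equation}\label{kink}
\|\varphi-H(\cdot-b)\|_{L^2}\le C\delta .
\end{equation}
To see this, take $b=0$ and $w=\varphi-H$. Then $w(0)=0$ and $w'-h'(H)w=\varphi'-h(\varphi)+O(w^2)$ as long as $|w|\le1$. Hence
\[
w(y)=\int_0^y\frac{H'(y)}{H'(s)}\big(\varphi'-h(\varphi)+O(w^2)\big)(s)\,ds .
\]
For $s$ between $0$ and $y$, the kernel is at most $Ce^{-\nu|y-s|}$ for some $\nu>0$. On any interval $[-L,L]$ where $|w|\le\delta_1$, Young's inequality gives $\|w\|_{L^2}+\|w\|_{L^\infty}\le C\delta+C\delta_1\|w\|_{L^2}$. Fix $\delta_1$ small. For $\delta\ll\delta_1$, continuity in $L$ yields \eqref{kink}.

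Now fix $t$ and $I$. For $\omega=(x,x')\in I$, put $\widetilde\phi(\omega,y)=\phi(t,x,x',y+f(\xi))$. Up to the shift in $y$, we have $\partial_x\widetilde\phi=\frac12(X\phi-p)$ and $\nabla'\widetilde\phi=r$. By Poincar\'e's inequality on $I$,
\[
\int_I\Big(\int_I\|\widetilde\phi(\omega,\cdot)-\widetilde\phi(\omega',\cdot)\|_{L^2_y}^2\,d\omega+\|\beta(t,\omega',\cdot)\|_{L^2_y}^2\Big)d\omega'\le C\cE(t).
\]
Choose $\omega'$ for which the outer integrand is at most $C\cE(t)$, and apply \eqref{kink} to $\widetilde\phi(\omega',\cdot)$. Together with \eqref{wallE}, this proves \eqref{wallloc}. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec4}

\subsection{Cross Sections Near a Vortex}

We use the following standard properties of the vortex \cite{JT,GS}. It is smooth, $|\Phi_*|<1$, and $\Phi_*$ vanishes only at the origin. The quantities $1-|\Phi_*|^2$, $D\Phi_*$, $F_*$ and their covariant derivatives decay exponentially, while $\nabla^mA_*=O(|y|^{-1-m})$.

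The translation modes and gauge modes are
\[
\tau_j=(D_j\Phi_*,F_{*j1},F_{*j2}),\qquad \zeta_\gamma=(i\gamma\Phi_*,\nabla\gamma),\quad\gamma\in H^1(\R^2;\R).
\]
The second equation in \eqref{AH} gives $\langle\tau_j,\zeta_\gamma\rangle=0$. Radial symmetry gives $\langle\tau_j,\tau_l\rangle=\sigma\delta_{jl}$ for some $\sigma>0$. Our one spectral input is the theorem of Gustafson and Sigal \cite[Theorem 1]{GS}: \emph{for the pairs $(\lambda,N)$ in Theorem \ref{thm2}, there is $\nu>0$ such that the Hessian of $\cW$ at $u_*$ satisfies}
\begin{equation}\label{GS}
\cW''(u_*)[w,w]\ge\nu\|w\|^2\qquad\text{\emph{for all $w\in H^1$ orthogonal to all $\tau_j$ and $\zeta_\gamma$.}}
\end{equation}

Let $\cO$ be the orbit of $u_*$ under translations and $H^1_{\rm loc}$ gauge transformations. These maps act isometrically on differences of cross sections. Put
\[
d(u)=\inf_{\widetilde u\in\cO}\|u-\widetilde u\|=\inf_{z\in\R^2}\dist(u,u_*(\cdot-z)).
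\]

\begin{Lemma}\label{tube}
There is $d_0>0$ such that every $u$ with $d(u)<d_0$ has a unique nearest point in $\cO$. The center $a(u)\in\R^2$ of this point is gauge invariant, satisfies $a(u(\cdot-z))=a(u)+z$, and is smooth under perturbations of $u$ in $\cH$. Define $G_j(u)\in\cH$ by $\sigma\,da_j(u)[w]=-\langle G_j(u),w\rangle$. Then
\begin{equation}\label{Gest}
|a(u_*+w)|+\sum_j\|G_j(u_*+w)-\tau_j\|\le C\|w\|\qquad\text{for }\|w\|<d_0 .
\end{equation}
\end{Lemma}

\begin{proof}
For $s=(z,\gamma)\in\R^2\times H^1$, set $\Phi_z=e^{iz\cdot A_*}\Phi_*(\cdot-z)$ and
\[
\mu(s)=\big(e^{i\gamma}\Phi_z,\;A_*(\cdot-z)+\nabla(z\cdot A_*+\gamma)\big)-u_* ,
\]
so that $u_*+\mu(s)\in\cO$. We have
\[
\partial_{z_j}\Phi_z=e^{iz\cdot A_*}\Big(-(D_j\Phi_*)(\cdot-z)+i\big(A_{*j}-A_{*j}(\cdot-z)\big)\Phi_*(\cdot-z)\Big)=O(|y|^{-2}),
\]
and the same bound holds for higher $z$-derivatives. The map $\gamma\mapsto e^{i\gamma}-1$ is smooth from $H^1$ to $L^2$, since $H^1\subset L^p$ for $2\le p<\infty$. Thus $\mu$ is a smooth map into $\cH$. Its differential at $0$ is $(z,\gamma)\mapsto-z\cdot\tau+\zeta_\gamma$, and
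\begin{equation}\label{gram}
\|d\mu(0)s\|^2=\sigma|z|^2+\|\nabla\gamma\|_{L^2}^2+\|\gamma\Phi_*\|_{L^2}^2\ge C^{-1}\big(|z|^2+\|\gamma\|_{H^1}^2\big).
\end{equation}

We claim that if $\widetilde u\in\cO$ and $\|\widetilde u-u_*\|$ is small, then $\widetilde u=u_*+\mu(s)$ with $s$ small. Let $z$ be the center of $\widetilde u$. Since $|\Phi_*|(\cdot-z)-|\Phi_*|$ is small in $L^2$, the vector $z$ is small. Hence $\widetilde u-u_*-\mu(z,0)$ is small. It has the form $((e^{i\gamma}-1)\Phi_z,\nabla\gamma)$ with $\gamma\in H^1_{\rm loc}$. On every unit square $I$, the norm $\|\Phi_z\|_{L^2(I)}$ is bounded below uniformly. Poincar\'e's inequality therefore provides an integer $k_I$ with
\[
\|\gamma-2\pi k_I\|_{L^2(I)}\le C\|\nabla\gamma\|_{L^2(I)}+C\|(e^{i\gamma}-1)\Phi_z\|_{L^2(I)} .
\]
Use the squares with corners in $\frac12\mathbb Z^2$. Overlapping squares have the same $k_I$, so $k_I=k$ is constant. Summing the squares of these inequalities shows that $\gamma-2\pi k$ is small in $H^1$. This proves the claim.

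If $d(u)<d_0$, a symmetry brings $u$ to the form $u_*+w$ with $\|w\|<d_0$. By the claim, for small $d_0$ we need only minimize $\|w-\mu(s)\|^2$ over a fixed small ball. By \eqref{gram}, this function of $s$ is strictly convex there. The implicit function theorem gives a critical point $s(w)=(z(w),\gamma(w))$, smooth in $w$, with $s(0)=0$. It is the unique minimizer, and $a(u_*+w)=z(w)$. Linearizing the equation $d\mu(s)^*(w-\mu(s))=0$ gives $\sigma\,dz_j(0)[w]=-\langle\tau_j,w\rangle$, which implies \eqref{Gest}. The invariance properties follow from uniqueness.
\end{proof}

The next lemma requires closeness to $\cO$ only in $L^2$.

\begin{Lemma}\label{coer}
If $d_0$ is small enough, every cross section $u$ of a localized solution with $d(u)<d_0$ satisfies $\|G_j(u)\|\le C$ and
\begin{equation}\label{coerest}
d(u)^2+\sum_j\|U_j-G_j(u)\|^2\le C\big(\cW(u)-\cW(u_*)\big).
\end{equation}
\end{Lemma}

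\begin{proof}
All quantities in the statement are invariant, so we may assume that the nearest point is $u_*$. Then $u=u_*+w$, where $w=(\psi,\alpha)$ has norm $d(u)$ and is orthogonal to all $\tau_j$ and $\zeta_\gamma$. Orthogonality to $\zeta_\gamma$ means that $\Div\alpha=\Im(\overline{\Phi_*}\psi)$. Also $\curl\alpha=F_{12}-F_{*12}\in L^2$, so $\alpha\in H^1$. With $D^*=\nabla-iA_*$, we have
\begin{equation}\label{DPhi}
D\Phi=D^*\Phi_*+D^*\psi-i\alpha\Phi_*-i\alpha\psi .
\end{equation}
Since $\Phi$ and $A_*$ are bounded, this shows that $\psi\in H^1$.

By inspection, $\cW''(u_*)[w,w]\ge\frac12\|\nabla\psi\|_{L^2}^2+\|\curl\alpha\|_{L^2}^2-C\|w\|^2$. Combining this with the formula for $\Div\alpha$ and with \eqref{GS}, we get $\cW''(u_*)[w,w]\ge C^{-1}\|w\|_{H^1}^2$.

Now expand $\cW(u_*+w)$. The linear term vanishes. By \eqref{DPhi} and the inequality $\|w\|_{L^4}^2\le C\|w\|\|w\|_{H^1}$, the cubic and quartic terms are bounded by
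\[
C\int\big(|w|^2|\nabla w|+|w|^3+|w|^4\big)\,dy\le C(d_0+d_0^2)\|w\|_{H^1}^2 .
\]
For small $d_0$, it follows that $\|w\|_{H^1}^2\le C(\cW(u)-\cW(u_*))$. Finally, \eqref{DPhi} gives $\|U_j-\tau_j\|\le C\|w\|_{H^1}$, and \eqref{Gest} completes the proof.
\end{proof}

From now on, $d$, $a$ and $G_j$ are evaluated at $u(t,x)$ and regarded as functions of $(t,x)$.

\begin{Lemma}\label{kin}
Let $Z$ be a constant vector in the $(t,x)$-plane. For a localized solution,
\begin{equation}\label{lip}
\dist\big(u(P),u(P+Z)\big)\le\int_0^1\|U_Z(P+\theta Z)\|\,d\theta .
\end{equation}
Also, $\dist(u_*(\cdot-z),u_*(\cdot-z'))\le\sigma^{1/2}|z-z'|$. On the set where $d<d_0$, the function $a$ is smooth, and
\begin{equation}\label{da}
\sigma\,\partial_Za_j=-\langle U_Z,G_j\rangle,\qquad \langle U_l,G_j\rangle=\sigma\delta_{lj}.
\end{equation}
\end{Lemma}

\begin{proof}
In any gauge,
\begin{equation}\label{gauge}
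\partial_Zu=U_Z+(iA_Z\Phi,\nabla_yA_Z).
\end{equation}
Choose the gauge so that $A_Z=0$ along the segment from $P$ to $P+Z$, for every $y$. Integrating \eqref{gauge} gives \eqref{lip}.

Next, fix $P_0=(t_0,x_0)$ and choose the gauge $(t-t_0)A_t+(x-x_0)A_x=0$. Then $A_t$ and $A_x$ are integrals of $F_{tx}$ along segments from $P_0$. They vanish at $P_0$ and decay rapidly in $y$, with all derivatives. By \eqref{gauge}, the map $P\mapsto u(P)-u(P_0)$ is smooth into $\cH$, with differential $Z\mapsto U_Z(P_0)$ at $P_0$. Lemma \ref{tube} now gives the smoothness of $a$ and the first identity in \eqref{da}.

Finally, for a fixed cross section $u$ and $e\in\R^2$, apply the first gauge choice to the family $\theta\mapsto u(\cdot+\theta e)$. Its derivative becomes $\sum_le_lU_l$. For $u=u_*$, this gives the bound on the distance between translates. In general, $a(u(\cdot+\theta e))=a(u)-\theta e$, and differentiating gives the second identity in \eqref{da}.
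\end{proof}

\subsection{Energy Estimates}

Write $E=F_{tx}$, and let $e$ be the density of $\cW$, so that $\cW(u)=\int e\,dy$. A dot between two $U$'s denotes the pointwise real inner product. The Lagrangian of \eqref{AH} is $L=\frac12E^2+\frac12U_\xi\cdot U_\eta-e$, and the stress-energy tensor
\[
S_{\mu\nu}=\Re(\overline{D_\mu\Phi}D_\nu\Phi)+g^{\alpha\beta}F_{\mu\alpha}F_{\nu\beta}+g_{\mu\nu}L
\]
is divergence free. Using $g_{\xi\eta}=-2$, $g^{\xi\eta}=-\frac12$ and $F_{\xi\eta}=-2E$, we compute
\begin{gather*}
S_{\xi\xi}=|U_\xi|^2,\qquad S_{\eta\eta}=|U_\eta|^2,\qquad S_{\xi\eta}=E^2+2e,\\
S_{\xi j}=U_\xi\cdot U_j-EF_{\xi j},\qquad S_{\eta j}=U_\eta\cdot U_j+EF_{\eta j}.
\end{gather*}
After integration in $y$, the conservation law becomes
\begin{equation}\label{cons}
\partial_\xi\int S_{\eta\nu}\,dy+\partial_\eta\int S_{\xi\nu}\,dy=0 .
\end{equation}

We now work on the set where $d<d_0$. Let $\mathbf e_1,\mathbf e_2$ be the standard basis of $\R^2$, and define
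\begin{gather*}
\cP=\|U_\eta\|^2,\qquad \cQ=\|U_X\|^2,\qquad \cB=\|E\|_{L^2_y}^2+2\cW(u)-2\cW(u_*),\\
R_j^\pm=U_j-G_j\pm(0,E\mathbf e_j),\\
\Lambda_j=\langle U_\eta,R_j^+\rangle,\qquad \Gamma_j=\langle U_X,R_j^+\rangle,\qquad \Theta_j=\langle U_\xi,R_j^-\rangle .
\end{gather*}
Thus $\cE(t)=\int(\cP+\cQ+\cB)\,dx$. Lemma \ref{coer} gives
\begin{equation}\label{Rest}
d^2+\|R_j^\pm\|^2\le C\cB,\qquad \|U_j\|\le C(1+\cB^{1/2}).
\end{equation}
In particular, $\cB\ge0$ and \eqref{CS} holds.

By \eqref{da}, we have $\int S_{\eta j}\,dy=\Lambda_j-\sigma\partial_\eta a_j$ and $\int S_{\xi j}\,dy=\Theta_j-\sigma\partial_\xi a_j$. In particular, $\Lambda$ and $\Theta$ are smooth. The component $\nu=\eta$ of \eqref{cons} is \eqref{I}. The remaining components are
\begin{align}
\partial_\xi\cB+\partial_\eta\|U_\xi\|^2&=0,\label{en}\\
\partial_\xi\Lambda+\partial_\eta\Theta&=2\sigma\,a_{\xi\eta}.\label{mom}
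\end{align}
Take the inner product of \eqref{mom} with $c$ and add \eqref{en}. Since $\partial_\eta c=0$, the result can be written as
\begin{equation}\label{pre}
\partial_\xi(\cB+c\cdot\Lambda)+\partial_\eta\mathcal A=f''\cdot\Lambda,\qquad \mathcal A=\|U_\xi\|^2+c\cdot\Theta-2\sigma\,c\cdot a_\xi+\sigma|c|^2 .
\end{equation}

The key point is that $\mathcal A$ is quadratic in the perturbation. Write $cU=\sum_jc_jU_j$, and likewise $cG$ and $cR^\pm$, so that $U_X=U_\xi+cU$. By \eqref{da},
\[
\mathcal A=\|U_\xi\|^2+\langle U_\xi,cR^-+2cG\rangle+\langle cU,cG\rangle .
\]
From the definitions, $cR^-+2cG=2cU-cR^+$ and $cG=cU-cR^++(0,Ec)$. The $\R^2$-component of $cU$ is $F_{12}\,(-c_2,c_1)$, which is orthogonal to $c$. Hence $\langle cU,(0,Ec)\rangle=0$, and
\[
\mathcal A=\|U_\xi+cU\|^2-\langle U_\xi+cU,cR^+\rangle=\cQ-c\cdot\Gamma .
\]
So \eqref{pre} is exactly \eqref{II}, and Lemma \ref{flux} applies on any trapezoid on which $d<d_0$.

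It remains to show that $d$ stays small. By \eqref{lip} and \eqref{data}, $d$ is finite and continuous, and $d\le\varepsilon$ at $t=0$. Suppose that $d\le d_0/2$ on a trapezoid $\Omega$, and let $(\xi,\eta)\in\Omega$. Lemma \ref{flux} gives
\[
\int_{-\xi}^\eta(\cP+\cB)(\xi,\eta')\,d\eta'\le C\varepsilon^2 .
\]
If $t=\xi+\eta\le1$, we apply \eqref{lip} along the line of constant $\xi$ back to $t=0$, and obtain $d(\xi,\eta)\le C\varepsilon$. If $t\ge1$, we choose $\eta'\in[\eta-1,\eta]$ at which $\cB(\xi,\eta')$ is at most its mean over that interval. Then \eqref{lip} and \eqref{Rest} give
\begin{equation}\label{dpoint}
d(\xi,\eta)\le C\Big(\int_{\eta-1}^\eta(\cP+\cB)(\xi,\eta')\,d\eta'\Big)^{1/2}\le C\varepsilon .
\end{equation}
Choose $\varepsilon_0$ so that $C\varepsilon_0<d_0/2$. By continuity in the height of $\Omega$, the assumption $d\le d_0/2$ holds on every trapezoid with $t_0<T$. Exhausting the strip by trapezoids, we conclude that for $t<T$,
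\begin{equation}\label{global}
\begin{gathered}
d\le C\varepsilon,\qquad 0\le\cE(t)\le C\cE(0),\\
\sup_{\xi_0}\int_{\xi=\xi_0}(\cP+\cB)\,dt+\sup_{\eta_0}\int_{\eta=\eta_0}(\cQ+\cB)\,dt\le C\varepsilon^2 .
\end{gathered}
\end{equation}

\subsection{Displacement Estimates}

Let $v=a-f(\xi)$ be the displacement of the string from the wave. By \eqref{da},
\[
\sigma\,\partial_\eta v_j=-\langle U_\eta,G_j\rangle,\qquad \sigma\,\partial_\xi v_j=-\langle U_X,G_j\rangle,
\]
and therefore
\begin{equation}\label{dv}
|v_\eta|\le C\cP^{1/2},\qquad |v_\xi|\le C\cQ^{1/2}.
\end{equation}
From \eqref{data}, \eqref{Gest} and \eqref{dv}, the initial values satisfy
\begin{equation}\label{vdata}
\|v|_{t=0}\|_{L^\infty}+\|v_t|_{t=0}\|_{L^1}+\|v_x|_{t=0}\|_{L^1}\le C\varepsilon .
\end{equation}

Equation \eqref{mom} is equivalent to $\partial_\xi(\sigma v_\eta-\Lambda)+\partial_\eta(\sigma v_\xi-\Theta)=0$. Apply \eqref{div} on the triangle with vertex $P=(\xi_0,\eta_0)$. The derivatives $v_\eta$ and $v_\xi$ integrate exactly along the two sides, and we obtain
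\begin{align}\label{dAl}
v(P)&=\frac12\Big(v|_{t=0,\,x=2\xi_0}+v|_{t=0,\,x=-2\eta_0}\Big)+\frac12\int_{\rm bottom}v_t-\frac1{4\sigma}\int_{\rm bottom}(\Lambda+\Theta)\nonumber\\
&\qquad+\frac1{2\sigma}\int_{\rm right}\Lambda+\frac1{2\sigma}\int_{\rm left}\Theta .
\end{align}
Since $U_\xi=U_X-cU$, the bounds \eqref{Rest} give
\begin{equation}\label{LT}
|\Lambda|\le C(\cP+\cB),\qquad |\Theta|\le C\big(\cQ^{1/2}+|c|+|c|\,\cB^{1/2}\big)\cB^{1/2}.
\end{equation}
Thus $\Lambda$ is integrated along the side on which \eqref{global} controls $\cP+\cB$, and $\Theta$ along the side on which it controls $\cQ+\cB$. We get $\int_{\rm right}|\Lambda|\le C\varepsilon^2$. Since $f'\in L^2$, we also get
\begin{equation}\label{left}
\int_{\rm left}|\Theta|\le C\big(\varepsilon+\|f'\|_{L^2}\big)\Big(\int_{\rm left}\cB\Big)^{1/2}\le C\varepsilon .
\end{equation}
In the same way, $\int_{t=0}(|\Lambda|+|\Theta|)\,dx\le C\varepsilon$. Inserting these bounds and \eqref{vdata} into \eqref{dAl} yields
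\begin{equation}\label{vbound}
|a(t,x)-f(\xi)|\le C\varepsilon\qquad\text{for all }t<T,\ x\in\R .
\end{equation}

\subsection{Conclusion of the Proof}

By the definition of $a$ and Lemma \ref{kin}, for every $z\in\R^2$,
\begin{equation}\label{tri}
\dist\big(u(t,x),u_*(\cdot-z)\big)\le d(t,x)+\sigma^{1/2}|a(t,x)-z| .
\end{equation}
Taking $z=f(\xi)$ and using \eqref{global} and \eqref{vbound} proves \eqref{stab}.

Finally, suppose that $T=\infty$. Fix $\xi_0$ and let $\eta_0\to\infty$ in \eqref{dAl}. The value of $v$ at $t=0$, $x=-2\eta_0$ converges by \eqref{vdata}. The integrals over the bottom and the right side converge absolutely. By \eqref{global}, Lemma \ref{decay} applies and gives $\int_{\rm left}\cB\to0$. The last integral in \eqref{dAl} therefore tends to zero, by \eqref{left}. Hence the limit
\[
v_\infty(\xi)=\lim_{\eta\to\infty}v(\xi,\eta)
\]
exists for every $\xi$, and $|v_\infty|\le C\varepsilon$. By \eqref{dv} and \eqref{global}, we have $\int_{-\eta}^\infty|v_\xi(\xi,\eta)|^2\,d\xi\le C\varepsilon^2$ uniformly in $\eta$. Weak lower semicontinuity then gives $\|v_\infty'\|_{L^2}\le C\varepsilon$.

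Set $f_\infty=f+v_\infty$, so that $a(\xi,\eta)\to f_\infty(\xi)$ as $\eta\to\infty$. Since $\cP+\cB$ is integrable on each line of constant $\xi$, the first inequality in \eqref{dpoint} shows that $d(\xi,\eta)\to0$ as well. Now \eqref{tri} with $z=f_\infty(\xi)$ gives \eqref{asym}. \qed

\end{document}
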